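\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\T{\mathcal T}
\def\D{\mathcal D}
\def\V{\mathcal V}
\def\g{\mathbf g}
\def\dist{\operatorname{dist}}

\title[Uniform bounds for iterated Fourier integrals]{Uniform bounds for iterated Fourier integrals of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $L^p$ and variation norm bounds for iterated Fourier integrals of every degree. The constants are independent of the slopes, and indeed of arbitrary increasing reparametrizations of the frequencies. The range of Lebesgue exponents is exact for this class, and the variation exponent is sharp up to the endpoint. Special cases are the full range of uniform bounds for the bilinear Hilbert transform and uniform bounds for the bi-Carleson, biest and simplex operators. The proof is an induction on the degree, starting from the variation norm Carleson theorem.
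\end{abstract}

\maketitle

\section{Introduction}

An iterated Fourier integral is a product of Fourier inversion integrals in which the frequencies must occur in order. We let each frequency be measured on its own scale. Given increasing homeomorphisms $a_1,\dots,a_n$ of $\R$, Schwartz functions $f_1,\dots,f_n$ and an interval $\omega$, put
\begin{equation}\label{defS}
S(\omega)(x)=\int_{\substack{t_1<\dots<t_n\\ t_1,\dots,t_n\in\omega}}\ \prod_{j=1}^n\widehat f_j(a_j(t_j))\,e^{2\pi i x a_j(t_j)}\,da_j(t_j).
\end{equation}
Its $r$-variation is
$$\V^rS(x)=\sup\Big(\sum_\ell|S(\omega_\ell)(x)|^r\Big)^{1/r},$$
the supremum being over finite families of disjoint intervals. It dominates the $n$-linear multiplier $S(\R)$ and the maximal operator $\sup_\omega|S(\omega)|$. We study the inequality
\begin{equation}\label{main}
\|\V^rS\|_p\le C\prod_{j=1}^n\|f_j\|_{p_j},\qquad \frac1p=\sum_{j=1}^n\frac1{p_j}.
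\end{equation}

For $n=1$ the map $a_1$ plays no role, and we write $\V^rf_1$ for $\V^rS$. The variation norm Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem 1.2]{osttw} states that
\begin{equation}\label{osttw}
\|\V^uf\|_q\le C_{u,q}\|f\|_q\qquad\text{if } u>2 \text{ and } u'<q<\infty .
\end{equation}

For $n=2$, $a_1(t)=t$ and $a_2(t)=\beta t$, the operator $S(\R)$ is a combination of the pointwise product and a bilinear Hilbert transform, bounded by the work of Lacey and Thiele \cite{lt1,lt2}. It degenerates as $\beta\to0$. Bounds uniform in $\beta$ were obtained for some exponents by Thiele \cite{thiele}, Grafakos and Li \cite{gl1}, and Li \cite{li}. The range $1<p_1,p_2<\infty$, $p>2/3$ was reached by Oberlin and Thiele \cite{ot} in a Walsh model, and by Uraltsev and Warchalski \cite{uw} on the real line. The recent $L^3$ bound for the triangular Hilbert transform \cite{openai} gives another approach at the symmetric exponent. Nonlinear $a_j$ lead to bilinear multipliers bounded by curves. Particular curves and staircases are treated in \cite{gl2,dg,st,ciccone}, and curves avoiding the degenerate directions in \cite{chl}.

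The integrals of higher degree are the terms of the Picard series for AKNS systems. For fixed linear $a_j$, Muscalu, Tao and Thiele bounded the biest operator, which is $S(\R)$ for $n=3$ \cite{biest}, the bi-Carleson operator, which is the maximal operator for $n=2$ \cite{bicarleson}, and $S(\R)$ for all $n$ on $L^2\times\dots\times L^2$ \cite{simplex}. Do, Muscalu and Thiele \cite{dmt} proved \eqref{main} for $n=2$ and a fixed slope. They pointed out that Lyons' theory of rough paths \cite{lyons} then gives estimates for larger $n$. As far as we know, none of these estimates was known uniformly in the slopes. The uniform multilinear estimates of \cite{mttuniform} concern symbols singular along a line, while the symbol of $S(\R)$ jumps across hypersurfaces.

We prove uniform bounds for this whole hierarchy, and determine their range.

\begin{theorem}\label{main1}
Let $n\ge1$, $1<p_1,\dots,p_n<\infty$ and $0<r<\infty$. Assume
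\begin{align}
\frac1{p_j}+\frac1{p_{j+1}}&<\frac32\qquad(1\le j<n),\label{pairs}\\
\frac1r&<\sum_{j=1}^n\min\Big(\frac12,\,1-\frac1{p_j}\Big).\label{varexp}
\end{align}
Then \eqref{main} holds with a constant independent of $a_1,\dots,a_n$.
\end{theorem}

\begin{theorem}\label{main2}
Let $1<p_1,\dots,p_n<\infty$. If $\|S(\R)\|_p\le C\prod_j\|f_j\|_{p_j}$ with $C$ independent of $a_1,\dots,a_n$, then \eqref{pairs} holds. If \eqref{main} holds for $a_j(t)=t$, then $1/r$ is at most the right-hand side of \eqref{varexp}.
\end{theorem}

Condition \eqref{pairs} is automatic for $p\ge1$, so the whole open Banach range is covered in every degree. For $n=2$ and a fixed slope we claim no new exponents. The new points there are the uniformity of the maximal and variational bounds and the absence of any regularity assumption on the $a_j$. The theorem of \cite{uw} is a special case, and its proof is not used.

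For equal exponents $p_j=q>4/3$ and any $u>\max(2,q')$, the integral of degree $n$ has finite $u/n$-variation almost everywhere. These are the bounds which make the partial Fourier integrals a rough path. Lyons' extension from the first two degrees needs $u<3$, hence $q>3/2$, whereas $4/3$ is the exact threshold for our class. We do not treat equality in \eqref{varexp}, and we do not assert that \eqref{pairs} is necessary for linear $a_j$.

The proof uses the variation norms of the integrals of lower degree as sizes in a time-frequency decomposition. Apart from \eqref{osttw} it needs only textbook facts. Several of its devices are borrowed. The selection in Lemma \ref{select1} follows the mass lemma of \cite{lt3}. The summability of the boundaries of a tree, and its use in telescoping sums, come from \cite{mttuniform}. The use of BMO bounds for counting functions is taken from \cite{osttw,ot}. The easy case of the induction is the argument of Young \cite{young} and Lyons \cite{lyons}. The first example for Theorem \ref{main2} is a version, with many scales, of Lacey's example \cite{lacey}.

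Section \ref{trees} contains the estimate for a single tree and two selection lemmas. Section \ref{proof} combines them and proves both theorems.

\section{Trees}\label{trees}

In this section $n\ge2$. Reparametrizing $t$, which does not change $\V^rS$, we assume
$$a_1(t)+\dots+a_n(t)=t .$$
We fix positive numbers $\alpha_0,\dots,\alpha_n$ and $r$ with
\begin{equation}\label{alphas}
\begin{gathered}
\alpha_j+\alpha_{j+1}>\tfrac12\quad(1\le j<n),\qquad \alpha:=\alpha_1+\dots+\alpha_n<1,\\
\tfrac12<\tfrac1r<\alpha,\qquad 1-\alpha<\alpha_0<\tfrac1{r'} .
\end{gathered}
\end{equation}
We also fix $s=1/(2n)$, a number $\nu_0\ge0$, and then a sufficiently large $\nu$. Constants may depend on these parameters, but never on the $a_j$. For an interval $I$ put
$$\rho_I(y)=1+\dist(y,I)/|I| .$$
The spectrum of a function is the support of its Fourier transform, $\psi(D)$ is the Fourier multiplier with symbol $\psi$, and $M$ is the Hardy--Littlewood maximal operator. We fix an even smooth $\varphi$ with $0\le\varphi\le1$, equal to one on $[-1/2,1/2]$ and supported in $[-1,1]$. We take it of the form $\cos^2$ of a smooth function, so that $\varphi(1-\varphi)$ is the square of a real function in $C_c^\infty$. By $\varphi_J$ we denote its translate and dilate adapted to the interval $J$.

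For a bounded function $m(t_1,\dots,t_n)$ let $[m]$ be the integral \eqref{defS} taken over $\R^n$ against $m$. If $m$ is supported in $\omega^n$, then $[m]$ has spectrum in $\overline\omega$. Let $\chi$ be the indicator of $t_1<\dots<t_n$. Null sets are ignored in identities between symbols.

A \emph{word} is a nonempty proper subset $w$ of $\{1,\dots,n\}$ consisting of consecutive indices. Let $S_w(\omega)$ be the iterated integral formed with the indices in $w$, and put
$$a_w=\sum_{j\in w}a_j,\qquad \alpha_w=\sum_{j\in w}\alpha_j .$$
Then $S_w(\omega)$ has spectrum in $a_w(\overline\omega)$. Let $V_w(\omega)$ be the $(1/\alpha_w)$-variation of $S_w$ over subintervals of $\omega$. At every point, $V_w(\omega)^{1/\alpha_w}$ is superadditive in $\omega$.

Consider a partition of $\{1,\dots,n\}$ into words $w$, with intervals $\omega_w$. The product $\prod_wS_w(\omega_w)$ equals $[m]$ for an indicator function $m$. We call a symbol \emph{split} if it is an integral of such indicators against a signed measure of total mass $O(1)$. Two observations will be used often.
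\begin{enumerate}
\item[(i)] A split symbol times the indicator of a box is split, and has a representation in which $\omega_w$ lies in the $j$-th side of the box for all $j\in w$. To see this, cut all intervals at the endpoints of the sides.
\item[(ii)] A product of order relations between $t_j$ and $t_{j+1}$ which omits at least one $j<n$ is split. Indeed $1_{t_j>t_{j+1}}=1-1_{t_j<t_{j+1}}$.
\end{enumerate}

Let $e_{\theta,\lambda}$ be the indicator of $\theta-\lambda\le t_1<\theta\le t_n<\theta+\lambda$. The symbol $\chi e_{\theta,\lambda}$ is split. With $\kappa(u)=\max(1-u,0)$ we have, for $t_1<t_n$,
\begin{equation}\label{partition}
\frac1{2\lambda}\int e_{\theta,\lambda}\,d\theta=\kappa\Big(\frac{t_n-t_1}{2\lambda}\Big)-\kappa\Big(\frac{t_n-t_1}{\lambda}\Big).
\end{equation}
The sum of these functions over $\lambda\in2^{\mathbb Z}$ is one. Moreover,
\begin{equation}\label{straddle}
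\chi\,1_{t_1<t<t_n}\,\kappa\Big(\frac{t_n-t_1}{\lambda}\Big)=\frac1\lambda\int_t^{t+\lambda}\chi\,1_{\theta-\lambda<t_1<t<t_n<\theta}\,d\theta
\end{equation}
is split. Define
$$B_{t,\lambda}=\frac1{2\lambda}\int_{t-4\lambda}^{t+4\lambda}[\chi e_{\theta,\lambda}]\,d\theta ,$$
and define $B^+_{t,\lambda}$ and $B^-_{t,\lambda}$ by inserting $1_{t_1>t}$ and $1_{t_n<t}$, respectively, in the symbol.

A \emph{tree} is a finite collection $\T$ of dyadic intervals with a largest element $Q$, its top, which contains every dyadic interval lying between one of its elements and $Q$. When $Q=[0,1)$, let $E_k$ be the union of the intervals of length $2^{-k}$ in $\T$, and let $k(x)$ be the largest $k$ with $x\in E_k$.

A sequence $(u_k)$ is \emph{tame} on such a tree if $|u_k|\le C\rho_I^C$ on $\R$ for all $I\in\T$ of length $2^{-k}$. Tameness is preserved by products, by the shift $k\mapsto k-1$, and by $\psi(2^{-k}D)$ for $\psi\in C_c^\infty$. The sequence is \emph{annular} if $u_k$ has spectrum in $\{c2^k\le|\xi|\le C2^k\}$, and \emph{square summable} if $\sum_k\int_{E_k}|u_k|^2\lesssim1$.

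\begin{lemma}[{\bf Boundary Terms}]\label{boundary}
Let $\T$ be a tree with top $[0,1)$ and let $(u_k)$ be tame. Let $\psi\in C_c^\infty$ be real and put $\psi_k=\psi(2^{-k}D)$.
\begin{enumerate}
\item[(a)] If $\int|v_k|\rho_I^{-C}\le C|I|$ for all $I\in\T$ of length $2^{-k}$, then
$$\sum_k\Big|\int_{E_k}\big((\psi_ku_k)\overline{v_k}-u_k\overline{\psi_kv_k}\big)\Big|\lesssim1 .$$
\item[(b)] If $(u_k)$ is annular, then $\sum_k|\int_{E_k}u_k|\lesssim1$.
\item[(c)] If $(u_k)$ is square summable, so is $(\psi_ku_k)$.
\item[(d)] If $u_k=\varphi(c2^{-k}D)f$ for one function $f$, then $(u_k-u_{k-1})_{k\ge1}$ is square summable.
\item[(e)] If $(u_k)$ is annular and square summable, then $\sup_k|\sum_{l\le k}1_{E_l}u_l|$ has weak $L^1$ norm $O(1)$.
\end{enumerate}
\end{lemma}

Proof: To the left endpoint $z$ of a component of $E_k$ assign the interval $[z-2^{-k},z-2^{-k-1})$. Since $[z-2^{-k},z)$ misses $E_l$ for all $l\ge k$, these dyadic intervals are pairwise disjoint. They lie in $[-1,1)$, so
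\begin{equation}\label{count}
\sum_k2^{-k}\#\partial E_k\lesssim1 .
\end{equation}

The $k$-th term in (a) is at most
$$\iint|1_{E_k}(x)-1_{E_k}(y)|\,2^k|\check\psi(2^k(x-y))|\,|u_k(y)v_k(x)|\,dx\,dy .$$
Where the integrand is nonzero, some $z\in\partial E_k$ lies between $x$ and $y$, and then $|x-y|=|x-z|+|y-z|$. By the rapid decay of $\check\psi$, each $z$ contributes $O(2^{-k})$. So (a) follows from \eqref{count}. For (b), take $v_k=1$, and $\psi$ equal to one on the annulus and zero at the origin. For (c), use $L^2$ boundedness on $1_{E_k}u_k$, and note that on $E_k$
$$|\psi_k(1_{E_k^c}u_k)(x)|\lesssim(1+2^k\dist(x,\partial E_k))^{-1}.$$

In (d) we have $u_{k-1}=\phi_ku_k$ with $\phi=\varphi(2c\,\cdot)$. Write $\phi(1-\phi)=\psi^2$. Two applications of (a) show that $\int_{E_k}(u_k-u_{k-1})\overline{u_{k-1}}$ equals $\int_{E_k}|\psi_ku_k|^2\ge0$ up to summable errors. Hence
$$\sum_{k\ge1}\int_{E_k}|u_k-u_{k-1}|^2\le C+\sum_{k\ge1}\int_{E_k}(|u_k|^2-|u_{k-1}|^2)\le C+\int_0^1|u_{k(x)}(x)|^2dx\lesssim1 .$$

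For (e), take $\psi$ as in (b), any subtree with top $[0,1)$ and sets $E_k'$, and any $|f|\le1_{[0,1)}$. By (a), the Cauchy--Schwarz inequality and Plancherel's theorem,
$$\sum_k\int_{E_k'}u_k\overline f=\sum_k\int_{E'_k}u_k\overline{\psi_kf}+O(1)=O(1).$$
Thus $\|\sum_k1_{E'_k}u_k\|_1\lesssim1$. Now end the subtree at the maximal intervals $I$, of length $2^{-k}$ say, on which $|\sum_{l\le k}u_l|$ exceeds a number $\Lambda$ somewhere. Since $(2^{-l}u_l')$ is tame, this sum oscillates by $O(1)$ on $I$. For large $\Lambda$ these intervals therefore have total length $O(1/\Lambda)$.\qed

\medskip

Let $\T$ be a tree with top $Q$ and let $t\in\R$. We say that $(\T,t)$ has \emph{right size} $\delta$ if, for all words $w$,
\begin{equation}\label{size}
V_w(\omega)\le\delta^{\alpha_w}\rho_{I'}^\nu\quad\text{on }\R
\end{equation}
whenever $I\subset I'$ belong to $\T$, $\omega\subset[t,t+8/|I|]$ and $|I'||a_w(\omega)|\le16$. Left size is defined with $[t-8/|I|,t]$. The larger interval $I'$ matters when $a_w$ grows slowly. For $I\in\T$ put
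$$A_I=\sum_{I\subset I'\subset Q}B_{t,1/|I'|},\qquad A_*(x)=\max_{x\in I\in\T}|A_I(x)|,$$
where $I'$ runs over dyadic intervals and $A_*=0$ off $Q$. Define $A_I^\pm$ and $A^\pm_*$ in the same way from $B^\pm$.

\begin{lemma}[{\bf Tree Estimate}]\label{treelemma}
If $(\T,t)$ has right size $\delta$, then $\|A^+_*\|_q\lesssim_q\delta^\alpha|Q|^{1/q}$ for all $q<\infty$. The same holds for $A^-_*$ and left size. If both sizes are $\delta$, then $\T$ is a disjoint union of trees whose tops have total length at most $2|Q|$, such that the sums $A_I$ formed in each of these trees satisfy $|A_I|\lesssim\delta^\alpha\rho_I^C$.
\end{lemma}

Proof: By translation, dilation, modulation and homogeneity, assume $Q=[0,1)$, $t=0$, $a_j(0)=0$ and $\delta=1$. The main point is that right size one implies
\begin{equation}\label{weak}
\|A^+_*\|_{1,\infty}\lesssim1 .
\end{equation}
While proving this, we restrict all symbols to $[0,\infty)^n$. Put
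$$\Phi_k=\varphi(2n2^{-k}D),\qquad\Delta_k=\Phi_k-\Phi_{k-1}.$$
We begin with three consequences of \eqref{size} and observation (i).
\begin{enumerate}
\item[(F1)] If $m_k$ is split and supported in $[0,8\cdot2^k]^n$, then $([m_k])$ is tame.
\item[(F2)] If, in addition, two consecutive variables are at least $c2^k$ on the support of $m_k$, then $([m_k])$ is square summable.
\item[(F3)] If $I\subset I'$ are in $\T$, with lengths $2^{-k}$ and $2^{-l}$, and $m$ is split and supported in $[0,2^k]^n$, then $|\Phi_l[m]|\lesssim\rho_{I'}^C$.
\end{enumerate}
The first is immediate. For (F2) put $v_k=\sum_wV_w([c2^k,8\cdot2^k])^{1/\alpha_w}$. Superadditivity gives $\sum_{k\le k(x)}v_k(x)\lesssim1$. Since $\alpha_j+\alpha_{j+1}>1/2$, we have $|[m_k]|\lesssim v_k^{1/2}$ on $E_k$. For (F3), all frequencies $a_j(t_j)$ are nonnegative. So $\Phi_l[m]$ is unchanged if we restrict $m$ to the box where $a_j(t_j)\le2^l/n$ for all $j$. All intervals that then occur satisfy $|a_w(\omega_w)|\le2^l$, and \eqref{size} applies.

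\smallskip
\emph{Step 1: making any given variable the largest.}
Let $\Gamma_k$ be the indicator of $[0,2^k)^n$ for $k\ge0$, and put $\Gamma_k=\Gamma_0$ for $k<0$. Let $b_0=\Gamma_0$, let $b_k$ be the indicator of $[2^{k-1},2^k)^n$ for $k\ge1$, and let $b=\sum_kb_k$. Define
$$\chi_j=(-1)^{n-j}1_{t_1<\dots<t_j>t_{j+1}>\dots>t_n},\qquad\zeta_j=\chi_j(1-b).$$
Then $\chi_n=\chi$. The difference $\chi_j-\chi_{j+1}$ imposes no relation between $t_j$ and $t_{j+1}$. By (ii), all differences $\chi_j-\chi_{j'}$ are split.

The symbol $\zeta_j(\Gamma_k-\Gamma_{k-1})$ is also split. Indeed, on its support the indices $i$ with $t_i\ge2^{k-1}$ form a word containing $j$. Once that word is specified, the order relations across its ends are automatic.

Write $B^+_{0,2^l}=[\chi\mu_l]$, where $\mu_l=2^{-l-1}\int_0^{4\cdot2^l}e_{\theta,2^l}\,d\theta$, and let $\mu=\sum_{l\in\mathbb Z}\mu_l$. The symbol $\chi\mu_l$ is supported in $[0,5\cdot2^l]^n$. For $l>k\ge0$, only $\theta\le2^k$ contribute to $\chi\mu_l\Gamma_k$, which is therefore $2^{k-l}$ times a split symbol. It follows that $\chi\mu(\Gamma_k-\Gamma_{k-1})$ is split for $k\ge1$, and that
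$$\chi\sum_{l=0}^k\mu_l-\chi\mu(\Gamma_k-\Gamma_0)$$
is split and supported in $[0,5\cdot2^k]^n$.

If $t_1<t_n/2$ and $e_{\theta,\lambda}\ne0$, then $\theta\le t_n<2(t_n-t_1)<4\lambda$. So $\mu=1$ for $t_1<t_n/2$, by \eqref{partition}. Hence $(\chi\mu-\zeta_n)(\Gamma_l-\Gamma_{l-1})$ is split and supported in $[2^{l-2},2^l]^n$. Finally,
$$(\zeta_n-\zeta_j)\Gamma_k=(\chi-\chi_j)(\Gamma_k-b_0-\dots-b_k).$$
Altogether, for every $j$ we have on $E_k$
\begin{equation}\label{step1}
\sum_{l=0}^kB^+_{0,2^l}=[\zeta_j\Gamma_k]+\sum_{l=1}^kG_{j,l}+O(1),
\end{equation}
where $G_{j,l}$ comes from a split symbol supported in $[2^{l-2},2^l]^n$. By (F1) and (F2), the sequence $(G_{j,l})_l$ is tame, annular and square summable.

\smallskip
\emph{Step 2: fast indices.}
Let $K_j$ be the set of $k\ge0$ with $a_j(2^k)\ge2^k/n$. Every $k\ge0$ lies in some $K_j$. Let $\T_j$ consist of the intervals in $\T$ that contain an interval of $\T$ of length $2^{-k}$ with $k\in K_j$. If nonempty, it is a tree, and it has the same sets $E_k$ as $\T$ for $k\in K_j$. Put
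$$M^j_k=\Phi_k[\zeta_j],$$
and fix an integer $d\ge4$ with $2^{-d}\le1/(16n)$.

Let $k\in K_j$. On the support of $\zeta_j$ the largest variable is $t_j$, and $t_j\ge2^k$ forces the total frequency to be at least $2^k/n$. So $M_k^j=\Phi_k[\zeta_j\Gamma_k]$. Also $\Phi_k$ fixes $[\zeta_j\Gamma_{k-d}]$, and $\Delta_k$ annihilates it. By (F1),
\begin{equation}\label{step2}
[\zeta_j\Gamma_k]-M_k^j=(1-\Phi_k)[\zeta_j(\Gamma_k-\Gamma_{k-d})]=O(1)\quad\text{on }E_k .
\end{equation}

We claim that the sequence
$$M^j_k-M^j_{k-1}=\Delta_k[\zeta_j(\Gamma_k-\Gamma_{k-d})],\qquad k\in K_j,\ k\ge1,$$
extended by zero for other $k$, is tame and square summable on $\T$. Tameness follows from (F1), and so we may assume $k>d$. The part of the symbol where a neighbor $t_{j\pm1}$ is at least $2^{k-d}$ is handled by (F2) and Lemma \ref{boundary}(c).

In the remaining part all variables other than $t_j$ are below $2^{k-d}$. It gives
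$$\Delta_k\big(Y_k\,S_{\{j\}}([2^{k-d},2^k))\big),$$
where $(Y_k)$ is tame and $Y_k$ has spectrum in $[0,2^{k-d}]$. Only frequencies of $f_j$ in $[2^k/(16n),2^k/(2n)]$ contribute, and these lie in $a_j([2^{k-d},2^k])$. We may therefore replace the second factor by $u_k-u_{k-4}$, where $u_l=\Phi_{l+1}S_{\{j\}}([0,\infty))$. By \eqref{size}, the sequence $(u_l)$ is tame on $\T_j$. Parts (d) and (c) of Lemma \ref{boundary} now prove the claim.

\smallskip
\emph{Step 3: changing the fast index.}
We show that $(M^j_k-M^j_{k-1})_{k\ge1}$, now for all $k$, is tame and square summable on $\T_j$. For two indices $j,j'$ put $U_l=\Phi_l[\chi_j-\chi_{j'}]$.

An interval of length $2^{-l}$ in $\T_j\cap\T_{j'}$ contains intervals of $\T$ of lengths $2^{-k}$ and $2^{-k'}$, with $k\in K_j$ and $k'\in K_{j'}$. As in Step 2, we may insert $\Gamma_{\max(k,k')}$ in the definition of $U_l$. By (F3), $(U_l)$ is tame on $\T_j\cap\T_{j'}$. By Lemma \ref{boundary}(d), its differences are square summable there.

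Given $k\ge1$, choose $j'$ with $k\in K_{j'}$. The intervals of length $2^{-k}$ in $\T_j$ then belong to $\T_{j'}$, and
$$M^j_k-M^j_{k-1}=(M^{j'}_k-M^{j'}_{k-1})+(U_k-U_{k-1})-\Delta_k[(\chi_j-\chi_{j'})b].$$
The first term was treated in Step 2. In the last term only the $b_l$ with $k-d\le l\le k$ contribute, so (F1), (F2) and Lemma \ref{boundary}(c) apply. This proves the assertion. Similarly, choosing $j'$ with $0\in K_{j'}$ gives $M_0^{j'}=0$, and hence $M_0^j=O(1)$ on $[0,1)$ if $\T_j$ is nonempty.

If $x\in E_k$ and $k\in K_j$, all dyadic intervals of length between $2^{-k}$ and $1$ containing $x$ lie in $\T_j$. So \eqref{step1} and \eqref{step2} bound $A^+_*$ by a constant plus $2n$ maximal functions as in Lemma \ref{boundary}(e). This proves \eqref{weak}.

\smallskip
\emph{Step 4: iteration.}
Replacing $f_j$ by $\overline{f_{n+1-j}}$ and $a_j(t)$ by $-a_{n+1-j}(-t)$ gives the analogue of \eqref{weak} for $A^-_*$. The difference $B_{0,\lambda}-B^+_{0,\lambda}-B^-_{0,\lambda}$ has as symbol $\chi1_{t_1<0<t_n}$ times \eqref{partition}. Its sums over $\lambda$ telescope to terms of the form \eqref{straddle}. So the analogue for $A_*$ holds if both sizes are one.

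Since $B_{0,2^l}$ is tame with spectrum in $[-5\cdot2^l,5\cdot2^l]$, we have
\begin{equation}\label{deriv}
|A_I'|\lesssim|I|^{-1}\rho_I^C\qquad(I\in\T).
\end{equation}
Hence, for a large constant $\Lambda$, the maximal $I\in\T$ with $\sup_I|A_I|>\Lambda$ have total length at most $1/2$. The intervals of $\T$ not contained in any of them form a tree, on which $|A_I|\lesssim\rho_I^C$ by \eqref{deriv}. The size hypothesis passes to the subtree below each stopping interval, so we can repeat the construction there. This gives the stated decomposition.

The same construction applies to $A^\pm$ under the one-sided hypothesis. It bounds $A^\pm_*(x)$ by $\Lambda$ times the number of tops containing $x$. That number exceeds $i$ on a set of measure at most $2^{-i}$, which gives the $L^q$ bounds.\qed

\medskip

We turn to the selection of trees. Fix a tree $\D$ with top $Q$. A \emph{mark} is a pair $(I_i,t_i)\in\D\times\R$. A finite family of marks is \emph{$N$-packed} if
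$$\sum_{I_i\subset I}|I_i|\le N|I|\quad\text{for all dyadic }I .$$
If moreover all $I_i$ lie in a dyadic interval $I_0$, the John--Nirenberg inequality and duality with $M$ give
\begin{equation}\label{jn}
\Big\|\sum_i\rho_{I_i}^{-2}\Big\|_q\lesssim_q N|I_0|^{1/q},\qquad1\le q<\infty .
\end{equation}
A compact interval $\omega$ is \emph{unmarked over $I$} if there is no mark with $I\subset I_i$ and $t_i\in\omega$. It is then unmarked over all larger dyadic intervals.

\begin{lemma}[{\bf Tree Selection for the Inputs}]\label{select1}
Assume that
\begin{equation}\label{hyp1}
\frac1{|I'|}\int_{I'}V_w(\R)^s\lesssim1
\end{equation}
for all words $w$ and all intervals $I'$ containing an element of $\D$. For each $m\ge0$ there is a $C2^m$-packed family of marks, empty for $m=0$, such that
$$V_w(\omega)\lesssim2^{-m\alpha_w}\rho_I^\nu\quad\text{on }\R$$
whenever $\omega$ is unmarked over $I\in\D$ and $|I||a_w(\omega)|\le16$.
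\end{lemma}

Proof: Fix $w$, write $J=a_w(\omega)$, and put $v=v(I,J)=\sup V_w(\omega)\rho_I^{-\nu}$. This is at most a constant, depending on the $f_j$, times $|J|$. Assume $|I||J|\le16$ and $v>0$.

All $S_w(\omega')$ with $\omega'\subset\omega$ have spectrum in $J$. After a common modulation they are reproduced by convolution with a Schwartz function at scale $|I|$. Since $1/\alpha_w\ge1$, Minkowski's inequality shows that $V_w(\omega)$ has local Lipschitz constant $O(v\rho_I^\nu/|I|)$.

Choose a point where the supremum is nearly attained. We find $l\ge0$ and an interval of length $\gtrsim|I|$ in $2^{l+3}I$ on which $V_w(\omega)\gtrsim2^{l\nu}v$. By \eqref{hyp1}, $V_w(\R)\lesssim2^{l/s}$ on half of that interval. Taking $\nu\ge1/s+3$, we obtain a set $H\subset2^{l+3}I$ with $|H|\gtrsim|I|$ on which
\begin{equation}\label{fraction}
V_w(\omega)/V_w(\R)\gtrsim2^{3l}v .
\end{equation}
In particular $v\lesssim1$, which settles the case $m=0$.

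For $m\ge1$ call $(I,J)$ heavy if $v>2^{-m\alpha_w}$. Enlarging $I$ increases $v$. So it suffices to mark the heavy pairs for which $|I|=\min(|Q|,2^{4-i})$, where $2^{i-1}<|J|\le2^i$. The numbers $i$ that occur are bounded below.

Fix $l$ and consider the heavy pairs with this value of $l$. Proceeding by increasing $i$, select a maximal family whose rectangles $2^{l+3}I\times J$ are disjoint. For a selected pair $(I',J')$, mark all $(I'',t)$ such that $I''\in\D$, $|I''|=|I'|$, $I''\subset2^{l+6}I'$, and $a_w(t)$ is an endpoint or the midpoint of $J'$.

The rectangle of any heavy pair $(I,J)$ meets that of a selected pair with $|I'|\ge|I|$ and $|J'|\le2|J|$. Then $J$ contains one of the three points, and the ancestor of $I$ of length $|I'|$ is one of the $I''$. So $\omega$ is marked over $I$.

Marks with $I''$ in a dyadic interval $I_0$ come from selected pairs whose sets $H$ lie in $2^{l+8}I_0$. Raise \eqref{fraction} to the power $1/\alpha_w$, integrate over $H$, and sum. By disjointness and superadditivity, these selected pairs satisfy
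$$2^{3l}2^{-m}\sum|I'|\lesssim2^l|I_0| .$$
Each produces $O(2^l)$ marks, so the marks are $C2^{m-l}$-packed. Summing over $l$ and $w$ completes the proof.\qed

\medskip

The variation norm will be dualized with the following data. For each $x$ we have finitely many disjoint open intervals $\omega_\ell(x)=(\sigma_\ell(x),\tau_\ell(x))$, with endpoints in a fixed finite set, and numbers $g_\ell(x)$. All of these depend measurably on $x$, and
$$\g=\Big(\sum_\ell|g_\ell|^{r'}\Big)^{1/r'}$$
is bounded with bounded support. For a compact interval or a point $J$ put
$$g_J=\sum_\ell g_\ell1_{J\subset\omega_\ell},\qquad\gamma_J=\max\{|g_\ell|:\ \sigma_\ell\in J\text{ or }\tau_\ell\in J\},$$
the maximum of the empty set being zero.

\begin{lemma}[{\bf Tree Selection for the Dual Function}]\label{select2}
Assume that
\begin{equation}\label{hyp2}
\frac1{|I'|}\int_{I'}\g^r\lesssim\Big(\frac{|I'|}{|I|}\Big)^{\nu_0}
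\end{equation}
for all $I\in\D$ and all intervals $I'\supset I$. For each $m\ge0$ there is a $C2^m$-packed family of marks, empty for $m=0$, such that
\begin{equation}\label{size0}
\frac1{|I|}\int\big(|\varphi_J(D)g_J|+\gamma_J\big)\rho_I^{-\nu}\lesssim2^{-m\alpha_0}
\end{equation}
whenever $J$ is unmarked over $I\in\D$ and $|I||J|\in\{8,64\}$.
\end{lemma}

Proof: By \eqref{hyp2}, the left-hand side of \eqref{size0} is $O(1)$. So we may assume that $m$ is large. We treat the two values of $|I||J|$ separately. Choose $u>2$ so close to $2$ that $\vartheta=u'/r'$ satisfies $\vartheta/2>\alpha_0$. For a small $\epsilon>0$ put
$$R=2^{\epsilon m},\qquad N=2^{(1-2\epsilon)m}.$$
In this proof, exponents denoted by $C$ do not depend on $\epsilon$ or $\nu$. We choose $\epsilon$ first and then $\nu$.

Call $(I,J)$ heavy if the left-hand side of \eqref{size0} exceeds $2^{-m\alpha_0}$. Proceeding by decreasing $|I|$, select a maximal family of heavy pairs $(I_i,J_i)$ with disjoint rectangles $3RI_i\times J_i$. Mark the endpoints of $J_i$ over all intervals of $\D$ of length $|I_i|$ in $9RI_i$. Every heavy pair is then marked. If the $I_i$ are $N$-packed, the marks are $CR^2N$-packed, as required.

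Suppose the $I_i$ are not $N$-packed. Take a finite subfamily which is not, and remove elements until its best packing constant lies in $[N,N+1]$. Then restrict to an interval $I_0\in\D$ where this constant is attained. We obtain an $(N+1)$-packed family with $I_i\subset I_0$ and $\sum|I_i|\ge N|I_0|$.

By duality there are functions $F_i$, with spectrum in $J_i$ and $|F_i|\lesssim\rho_{I_i}^{-\nu}$, such that
\begin{equation}\label{heavy}
2^{-m\alpha_0}N|I_0|\le\sum_i\Big(\int g_{J_i}\overline{F_i}+\int\gamma_{J_i}\rho_{I_i}^{-\nu}\Big).
\end{equation}
Put $F=\sum F_i$ and $\Sigma=\sum\rho_{I_i}^{-2}$. If $|I_{i'}|\le|I_i|$ and $J_{i'}$ meets $J_i$, then $J_{i'}$ contains an endpoint of $J_i$. So these $I_{i'}$ form two disjoint families. Since $|\langle F_i,F_{i'}\rangle|\lesssim\int_{I_{i'}}\rho_{I_i}^{-2}$, we get
\begin{equation}\label{bessel}
\|F\|_2^2\lesssim\sum_i|I_i|\lesssim N|I_0| .
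\end{equation}

Call $i$ \emph{relevant} at $x$ if $x\in RI_i$, and let $\mathcal N(x)\lesssim R^2\Sigma(x)$ be the number of relevant indices. Their intervals $J_i$ are disjoint. By \eqref{hyp2}, the indices that are not relevant contribute $O(R^{C-\nu}N|I_0|)$ to \eqref{heavy}.

For the relevant indices, $\sum_i\gamma_{J_i}\lesssim\g\,\mathcal N^{1/r}$, since each $\omega_\ell$ has only two endpoints. By H\"older's inequality, \eqref{hyp2} and \eqref{jn}, this has integral $O(R^CN^{1/r}|I_0|)$. It remains to estimate $\int\sum_\ell|g_\ell||Z_\ell|$, where $Z_\ell(x)$ is the sum of $F_i(x)$ over the relevant $i$ with $J_i\subset\omega_\ell(x)$. We claim that
\begin{equation}\label{antichain}
\big\|\,\|Z_\ell\|_{\ell^u}\big\|_2\lesssim(RN|I_0|)^{1/2}.
\end{equation}

Let $\Pi_i$ be the average of the Fourier projections to $(-\infty,\xi]$ against a smooth probability density in $\xi$ adapted to $J_i$. It fixes functions with spectrum to the left of $J_i$ and annihilates those with spectrum to the right. It is a contraction on $L^2$, and its kernel is $O(|I_i|^{\nu-1}|y|^{-\nu})$ for $|y|\ge|I_i|/2$.

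For $x\in RI_i$, let $P_i(x)$ be the sum of $F_{i'}(x)$ over the relevant $i'$ with $J_{i'}$ to the left of $J_i$. Let $H_i$ be the sum of the $F_{i'}$ with $i'\ne i$ and $J_{i'}\cap J_i\ne\emptyset$. Then
$$|\Pi_iF-P_i|\lesssim1+R^{2-\nu}\Sigma+|\Pi_iH_i|\quad\text{on }RI_i ,$$
where the first term accounts for $\Pi_iF_i$ and the second for the indices that are not relevant. By disjointness of the rectangles, $|H_i|\lesssim R^{2-\nu}\Sigma$ on $2RI_i$. Use the $L^2$ bound for this part of $H_i$, and the kernel bound for the rest. This gives
$$\int_{RI_i}|\Pi_iH_i|^2\lesssim R^{4-2\nu}\int_{2RI_i}(M\Sigma)^2 .$$
Sum over $i$ and use \eqref{jn}. If $\nu$ is so large that $R^{\nu-3}\ge N$, then
$$\sum_i\int_{RI_i}|\Pi_iF-P_i|^2\lesssim RN|I_0|+R^{6-2\nu}N^3|I_0|\lesssim RN|I_0| .$$

A nonempty sum $Z_\ell$ runs over consecutive relevant indices, from $i$ to $i'$ say, and equals $P_{i'}-P_i+F_{i'}$. Different $\ell$ give disjoint runs. By convexity, the $\ell^u$ norm of the corresponding differences $\Pi_{i'}F-\Pi_iF$ is at most $\V^uF$. So \eqref{antichain} follows from \eqref{osttw} with $q=2$ and \eqref{bessel}.

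We also have $\|Z_\ell\|_{\ell^1}\lesssim\mathcal N$, and hence $\|Z_\ell\|_{\ell^r}\lesssim\|Z_\ell\|_{\ell^u}^\vartheta\mathcal N^{1-\vartheta}$. Since $1/r+\vartheta/2<1$, we can apply H\"older's inequality with $\g\in L^r(RI_0)$, with \eqref{antichain}, and with \eqref{jn} for a finite $q$. This gives
$$\int\sum_\ell|g_\ell||Z_\ell|\lesssim R^CN^{1-\vartheta/2}|I_0| .$$
As $1/r\le1-\vartheta/2$, inequality \eqref{heavy} now reads
$$2^{-m\alpha_0}\lesssim R^CN^{-\vartheta/2}+R^{C-\nu}.$$
This is false for large $m$ if $\epsilon$ is small and $\nu$ is large.\qed

\section{Proof of the Main Theorems}\label{proof}

We decompose $S(\omega_\ell)$ by \eqref{partition}. The terms with $\theta$ far from the endpoints of $\omega_\ell$ are estimated in Proposition \ref{interior}, and those near the endpoints in Proposition \ref{ends}.

In both propositions, $\D$ is a tree with top $Q$ satisfying \eqref{hyp1} and \eqref{hyp2}. The marks given by Lemmas \ref{select1} and \ref{select2} for a number $m$ are said to have \emph{level} $m$. For $I\in\D$ and $\theta\in\R$ we write
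$$\lambda=1/|I|,\qquad J=[\theta-4\lambda,\theta+4\lambda].$$

\begin{proposition}[{\bf Interior Terms}]\label{interior}
We have
$$\Big|\sum_{I\in\D}\frac1{2\lambda}\int_\R c(I,\theta)\,d\theta\Big|\lesssim|Q|,\qquad\text{where}\quad c(I,\theta)=\int_I[\chi e_{\theta,\lambda}]\,\overline{\varphi_J(D)g_J}.$$
\end{proposition}

Proof: List the marks $(I_i,t_i)$ by increasing level. Assign $(I,\theta)$ to the first $i$ with $I\subset I_i$ and $t_i\in J$. If this mark has level $m$, then $J$ is unmarked over $I$ at level $m-1$, and so
\begin{equation}\label{single}
|c(I,\theta)|\lesssim2^{-m(\alpha+\alpha_0)}|I| .
\end{equation}
For pairs that are never assigned this holds for all $m$, so they contribute nothing. The marks of level $m$ satisfy $\sum|I_i|\lesssim2^m|Q|$, and $\alpha+\alpha_0>1$. It therefore suffices to bound the contribution of one mark $i$ of level $m$ by $C2^{-m(\alpha+\alpha_0)}|I_i|$.

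For $I\in\D$ with $I\subset I_i$, let $\eta(I)$ be $|I|$ times the distance from $t_i$ to the set of $t_{i'}$ with $i'<i$ and $I\subset I_{i'}$. It is infinite if that set is empty, and it decreases by a factor of at least two from an interval to a child. The $\theta$ for which $(I,\theta)$ is assigned to $i$ have measure at most $\eta(I)\lambda$. Since
$$\sum_{I:\ \eta(I)\le32}\eta(I)|I|\le64|I_i| ,$$
these intervals are handled by \eqref{single}.

The remaining intervals, if there are any, form a tree with top $I_i$. For them, all $\theta$ with $|\theta-t_i|\le4\lambda$ are assigned to $i$, and $[t_i-32\lambda,t_i+32\lambda]$ is unmarked over $I$ at level $m-1$. So this tree has left and right size $C2^{-m}$. Decompose it by Lemma \ref{treelemma} and consider one of the resulting trees.

Normalize its top to $[0,1)$ and $t_i$ to $0$, and multiply the $f_j$ and $g_\ell$ by constants to make the sizes one. Then $A_k=\sum_{l=0}^kB_{0,2^l}$ is tame. Also, \eqref{size0} holds with right-hand side $O(1)$ for the intervals $I$ of length $2^{-k}$ in the tree and $J_k=[-32\cdot2^k,32\cdot2^k]$. We have to show that
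\begin{equation}\label{onetree}
\sum_k\frac12\int_{-4}^4\int_{E_k}F_{k,\vartheta}\,\overline{\varphi_J(D)g_J}\,dx\,d\vartheta=O(1),
\end{equation}
where $\lambda=2^k$, $\theta=2^k\vartheta$ and $F_{k,\vartheta}=[\chi e_{\theta,\lambda}]$. For fixed $\vartheta$ the sequence $(F_{k,\vartheta})$ is tame, and $F_{k,\vartheta}$ has spectrum in $[\theta-\lambda,\theta+\lambda]$.

Let $g^0=g_{\{0\}}$. Since $0\in J\subset J_k$, both $|g^0-g_J|$ and $|g^0-g_{J_k}|$ are at most $\gamma_{J_k}$. We split $g_J=g^0-(g^0-g_J)$.

For the first part, put $h_k=\varphi_{J_k}(D)g^0$. By \eqref{size0}, $\int|h_k|\rho_I^{-\nu}\lesssim|I|$. As $h_k$ has spectrum in $J_k$, the sequence $(h_k)$ is tame. The products $F_{k,\vartheta}\overline{(h_k-\varphi_J(D)g^0)}$ are tame and annular. By Lemma \ref{boundary}(b), we may thus replace $\varphi_J(D)g^0$ by $h_k$. With $A_{-1}=0$, what remains is
$$\sum_k\int_{E_k}(A_k-A_{k-1})\overline{h_k}=\int_0^1A_{k(x)}\overline{h_{k(x)}}\,dx-\sum_{k\ge1}\int_{E_k}A_{k-1}\overline{(h_k-h_{k-1})}.$$
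The first term is $O(1)$ by tameness. In the second, $A_{k-1}$ has spectrum in $|\xi|\le5\cdot2^{k-1}$, while $h_k-h_{k-1}$ has spectrum in $8\cdot2^k\le|\xi|\le32\cdot2^k$. So Lemma \ref{boundary}(b) applies again.

For the second part, Lemma \ref{boundary}(a) allows us to move $\varphi_J(D)$ onto $F_{k,\vartheta}$, which it fixes. Now fix $x$. We may assume that one of the intervals $\omega_\ell(x)$, call it $\omega$, contains $0$. Let $z$ be the distance from $0$ to $\partial\omega$. The integrand at $x$ is
$$\overline{g^0(x)}\sum_{k\le k(x)}\frac12\int_{-4}^4F_{k,\vartheta}(x)1_{J\not\subset\omega}\,d\vartheta .$$
The terms with $8\cdot2^k<z$ vanish. For the others, the $\vartheta$ with $J\subset\omega$ have measure at most $2^{-k}z$, which is summable. So the sum is a difference of two of the $A_k(x)$ plus $O(1)$, and is bounded. It vanishes unless $z\le8\cdot2^{k(x)}$. Hence the integrand is $O(\gamma_{J_{k(x)}}(x))$.

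The set where $k(x)=k$ is a union of children of intervals of length $2^{-k}$ in the tree. By \eqref{size0}, the mean of $\gamma_{J_k}$ over each such child is $O(1)$. These children partition $[0,1)$ as $k$ varies, which proves \eqref{onetree}.\qed

\begin{proposition}[{\bf Endpoint Terms}]\label{ends}
For $x\in Q$ put
$$W_\ell(x)=\sum_{\substack{I\in\D,\ x\in I\\ 20\lambda\le|\omega_\ell(x)|}}\big(B^+_{\sigma_\ell(x),\lambda}(x)+B^-_{\tau_\ell(x),\lambda}(x)\big).$$
Then $\int_Q\sum_\ell|g_\ell||W_\ell|\lesssim|Q|$.
\end{proposition}

Proof: By symmetry we consider only $B^+$. For a mark $i$ of level $m$, let $\T_i$ consist of the $I\in\D$ with $I\subset I_i$ such that $[t_i,t_i+8\lambda]$ is unmarked over $I$ at all levels below $m$. If nonempty, $\T_i$ is a tree, and $(\T_i,t_i)$ has right size $C2^{-m}$. Let $A_i^*$ be its maximal function $A^+_*$, or zero if $\T_i$ is empty.

Fix $x$ and $\ell$, and write $\sigma=\sigma_\ell(x)$. For each $I$ in the sum, consider the least level at which $[\sigma,\sigma+16\lambda]$ is marked over $I$. If there is none, the term vanishes. This level does not increase as $I$ shrinks. So the terms of a given level $m$ correspond to a range $\lambda_0\le\lambda\le\lambda_1$ of dyadic numbers. Choose a mark $i$ of level $m$ over the interval of length $1/\lambda_0$, with $t_i\in[\sigma,\sigma+16\lambda_0]$. We claim that
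\begin{equation}\label{move}
\Big|\sum_{\lambda_0\le\lambda\le\lambda_1}B^+_{\sigma,\lambda}(x)\Big|\lesssim2^{-m\alpha}+A_i^*(x).
\end{equation}

Every split symbol supported in $[\sigma,\sigma+16\lambda_1]^n$ contributes $O(2^{-m\alpha})$ at $x$. This takes care of the terms with $\lambda<16\lambda_0$. For the others, $z=t_i-\sigma$ is at most $\lambda$, and $I\in\T_i$. Divide the symbol of $B^+_{\sigma,\lambda}$ into three parts.

Where $t_n<t_i$, only $\theta\in[\sigma,t_i]$ contribute, so this part is $O(2^{-m\alpha}z/\lambda)$. Where $t_1>t_i$, we obtain $B^+_{t_i,\lambda}$ except for a set of $\theta$ of measure $z$, so the error is of the same order. Both errors are summable in $\lambda$. Where $\sigma<t_1<t_i<t_n$, the restriction on $\theta$ is void. By \eqref{partition}, the sum over $\lambda$ then telescopes to two symbols of the form \eqref{straddle}, restricted to $t_1>\sigma$. This proves \eqref{move}.

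The chosen mark satisfies $x\in I_i$ and $t_i\in[\sigma_\ell,\tau_\ell)$. So different $\ell$ use different marks. Let $\mathcal N_m$ be the sum of $1_{I_i}$ over the marks of level $m$. The $\ell^r$ norm of the $B^+$ part of $W_\ell$ is then at most
$$C\sum_m\mathcal N_m^{1/r}\Big(2^{-m\alpha}+\max_{i\text{ of level }m}A_i^*\Big).$$
For large $q$, inequality \eqref{jn} and Lemma \ref{treelemma} give
$$\|\mathcal N_m\|_q\lesssim2^m|Q|^{1/q},\qquad\big\|\max_iA_i^*\big\|_q\lesssim2^{-m\alpha}(2^m|Q|)^{1/q}.$$
If $1/r+1/q<\alpha$, the series converges in $L^{r'}(Q)$, with norm $O(|Q|^{1/r'})$. H\"older's inequality and \eqref{hyp2} finish the proof.\qed

\medskip

Proof of Theorem \ref{main1}: We use induction on $n$. The case $n=1$ is \eqref{osttw}. Let $n\ge2$, and normalize $\|f_j\|_{p_j}=1$ and $\sum a_j(t)=t$. Put
$$\alpha_j^*=\min(1/2,1-1/p_j),\qquad\alpha^*=\sum_j\alpha_j^* .$$
Condition \eqref{pairs} says that $\alpha_j^*+\alpha_{j+1}^*>1/2$. Choose $\alpha_j<\alpha_j^*$ close to $\alpha_j^*$, so that $\alpha_j+\alpha_{j+1}>1/2$ and $\alpha>1/r$, and so that $\alpha>1$ if $\alpha^*>1$.

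With $1/p_w=\sum_{j\in w}1/p_j$, the induction hypothesis gives $\|V_w(\R)\|_{p_w}\lesssim1$ for all words $w$. Since $s<p_w$, the function
$$G=\sum_w\big(M(V_w(\R)^s)\big)^{p_w/s}$$
satisfies $\|G\|_1\lesssim1$. Also $G>0$, and $V_w(\R)\le G^{1/p_w}$ almost everywhere.

\smallskip
\emph{The case $\alpha>1$.} At a fixed point, the function
$$v(\omega)=\sum_w\big(G^{-1/p_w}V_w(\omega)\big)^{1/\alpha_w}$$
is superadditive and $O(1)$. For adjacent intervals $\omega'<\omega''$ we have
$$S(\omega'\cup\omega'')-S(\omega')-S(\omega'')=\sum_{j=1}^{n-1}S_{\{1,\dots,j\}}(\omega')\,S_{\{j+1,\dots,n\}}(\omega''),$$
which is $O(G^{1/p}v(\omega'\cup\omega'')^\alpha)$.

In a partition of a bounded interval $\omega$ into $P\ge2$ intervals, some two adjacent ones have a union with $v\le2v(\omega)/(P-1)$. Merge them and repeat. Since $\sum_P(P-1)^{-\alpha}<\infty$, the sum of $S$ over the partition differs from $S(\omega)$ by $O(G^{1/p}v(\omega)^\alpha)$. That sum tends to zero with the mesh, because $n\ge2$ and the $\widehat f_j$ are bounded. Hence $\V^rS\le\V^{1/\alpha}S\lesssim G^{1/p}$, as required.

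\smallskip
\emph{The case $\alpha<1$.} We have $1/p_j+\alpha_j^*>1/2$ for each $j$, so $\alpha^*>1-1/p$. We may therefore assume $\alpha>1-1/p$. Decreasing $r$ strengthens \eqref{main}, so we may also assume
$$\max(1/2,\,1-1/p)<1/r<\alpha .$$
Choose $\alpha_0$ as in \eqref{alphas}. By monotone convergence, it suffices to consider intervals with endpoints in a fixed finite set. We shall prove
\begin{equation}\label{dual}
\Big|\int\sum_\ell\overline{g_\ell(x)}\,S(\omega_\ell(x))(x)\,dx\Big|\lesssim1
\end{equation}
under the assumption $\|\g\|_{p'}\le1$ if $p>1$, and $\g\le G^{1-1/p}$ if $p\le1$. For $p>1$ this gives \eqref{main} by duality. For $p\le1$ it gives $\int G^{1-1/p}\V^rS\lesssim1$, and then
$$\int(\V^rS)^p\le\Big(\int G^{1-1/p}\V^rS\Big)^p\Big(\int G\Big)^{1-p}\lesssim1 .$$
If $p>1$, we add $(M(\g^r))^{p'/r}$ to $G$. As $r<p'$, we still have $\|G\|_1\lesssim1$. In both cases $\g\le G^{1-1/p}$ almost everywhere.

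Insert \eqref{partition} in $S(\omega_\ell)$. By dominated convergence we may keep only $2^{-K}\le\lambda\le2^K$, provided that our bounds do not depend on $K$. Only $\theta\in\omega_\ell$ contribute, and we distinguish three kinds of terms.

The terms with $J\subset\omega_\ell$ give
$$\sum_\lambda\frac1{2\lambda}\iint[\chi e_{\theta,\lambda}]\,\overline{g_J}\,dx\,d\theta .$$
Since $\varphi_J=1$ on the spectrum of $[\chi e_{\theta,\lambda}]$, we may replace $g_J$ by $\varphi_J(D)g_J$. We then split the integral in $x$ over the dyadic intervals $I$ of length $1/\lambda$.

The terms with $J\not\subset\omega_\ell$ and $20\lambda\le|\omega_\ell|$ give $B^+_{\sigma_\ell,\lambda}+B^-_{\tau_\ell,\lambda}$, paired with $g_\ell$. We split these integrals in the same way.

The remaining terms have $20\lambda>|\omega_\ell|$. Since $\theta$ ranges over a set of measure at most $|\omega_\ell|$, their sum is
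$$O\Big(\sum_{j=1}^{n-1}V_{\{1,\dots,j\}}(\omega_\ell)\,V_{\{j+1,\dots,n\}}(\omega_\ell)\Big).$$
By H\"older's inequality, this has $\ell^{1/\alpha}$ norm, and hence $\ell^r$ norm, $O(G^{1/p})$. Its contribution to \eqref{dual} is $O(\int G)$.

It remains to sum the first two kinds of terms over $I$. Define $G(I)$ like $G$, with each maximal function replaced by the supremum of the averages over the intervals containing $I$. Then $G(I)$ decreases as $I$ grows, $G\ge G(I)$ on $I$, and
\begin{equation}\label{lower}
G\ge\rho_I^{-C}G(I)\quad\text{on }\R .
\end{equation}
For $l\in\mathbb Z$, consider the dyadic intervals with $2^{-K}\le|I|\le2^K$ and $2^l<G(I)\le2^{l+1}$. They lie in $\{G>2^l\}$, so they are finite in number, and they form trees with disjoint tops.

Replace $f_j$ by $2^{-l/p_j}f_j$ and $g_\ell$ by $2^{-l(1-1/p)}g_\ell$. Then each of these trees satisfies \eqref{hyp1}. It also satisfies \eqref{hyp2}, with $\nu_0$ depending only on the exponents. For $p>1$ this follows from the definition of $G(I)$, and for $p\le1$ from \eqref{lower} and $\g\le G^{1-1/p}$.

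By Propositions \ref{interior} and \ref{ends}, a tree with top $Q$ contributes $O(2^l|Q|)$ to \eqref{dual}. The total is
$$O\Big(\sum_l2^l\,|\{G>2^l\}|\Big)=O(1).$$
This proves \eqref{dual} and closes the induction.\qed

\medskip

Proof of Theorem \ref{main2}: Assume the uniform bound for $S(\R)$, fix $j<n$, and put $1/q=1/p_j+1/p_{j+1}$. Take all $\widehat f_i$ compactly supported. For $i\ne j,j+1$, choose $a_i$ so that the sets $a_i^{-1}(\operatorname{supp}\widehat f_i)$ are already in the required order, on either side of those for $j$ and $j+1$. Then $S(\R)$ is the product of the other $f_i$ with the bilinear operator on $f_j,f_{j+1}$ whose symbol is $1_{\eta>\gamma(\xi)}$. Here $\gamma=a_{j+1}\circ a_j^{-1}$ is an arbitrary increasing homeomorphism. By the converse of H\"older's inequality, these bilinear operators map $L^{p_j}\times L^{p_{j+1}}$ to $L^q$ uniformly.

Take finitely many disjoint intervals $J$. Among the almost everywhere limits of our symbols are those which equal $1_{\eta>\xi}$ off the squares $J\times J$, and equal $0$ or $1$, as we please, on each square. Subtract two of them and apply Fatou's lemma and Khintchine's inequality. With $P_J$ the Fourier projection to $J$, we get
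$$\Big\|\Big(\sum_J|P_Jf|^4\Big)^{1/2}\Big\|_q\lesssim\|f\|_{p_j}\|f\|_{p_{j+1}}.$$

Let $N=K2^K$. Partition $[0,N]$ so that there are $2^{K-k}$ intervals of length $2^k$ for each $1\le k\le K$, and let $\widehat f=\varphi(\cdot/2N)$. The right-hand side is $O(N^{2-1/q})$. For $2^{-k-2}<x\le2^{-k-1}$ and $|J|=2^k$ we have $|P_Jf(x)|\gtrsim2^k$. Hence
$$\sum_{k=1}^K2^{-k}2^{q(K+3k)/2}\lesssim(K2^K)^{2q-1}.$$
For $q<2/3$, the term $k=1$ violates this as $K\to\infty$. For $q=2/3$ it reads $K\lesssim K^{1/3}$. So $q>2/3$, which is \eqref{pairs}.

For the second assertion, let $\phi$ be a nonzero smooth function supported in $[-1/4,1/4]$, and put
$$\widehat f_j(\xi)=\sum_{k=1}^N\epsilon_{jk}\,\phi(\xi-k).$$
If $p_j\le2$ take all $\epsilon_{jk}=1$, and otherwise choose signs by Khintchine's inequality. In both cases $\|f_j\|_{p_j}\lesssim N^{\min(1/2,1-1/p_j)}$. For $a_j(t)=t$, the symmetry of the integrand gives
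$$|S([k-\tfrac12,k+\tfrac12))|=|\check\phi|^n/n!\qquad(1\le k\le N).$$
So $\|\V^rS\|_p\gtrsim N^{1/r}$, and the assertion follows on letting $N\to\infty$.\qed

\end{document}
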